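\documentclass[12pt]{article}
\usepackage[margin=2.8cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Qb}{\overline{\mathbb{Q}}}
\newcommand{\wt}{\widetilde}
\newcommand{\CO}{\mathcal{CO}}
\newcommand{\A}{\mathcal{A}}
\DeclareMathOperator{\Ham}{Ham}
\DeclareMathOperator{\Mas}{Mas}
\DeclareMathOperator{\lev}{lev}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\dv}{div}

\theoremstyle{plain}
\newtheorem{theo}{Theorem}[subsection]
\newtheorem{theox}{Theorem}
\renewcommand{\thetheox}{\Alph{theox}}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{question}[theo]{Question}
\theoremstyle{definition}
\newtheorem{remark}[theo]{Remark}
\newtheorem{example}[theo]{Example}
\numberwithin{equation}{subsection}

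\title{Non-displaceable tori and $p$-adic spectral invariants}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We define spectral invariants over Novikov fields in which a prime number has positive valuation. Varying this valuation gives a continuum of Entov--Polterovich quasimorphisms, with pairwise disjoint superheavy Lagrangian tori, on every monotone toric manifold of dimension at least four and on monotone manifolds with a suitable Donaldson divisor. In particular, we determine which Chekanov tori in $\C P^n$ are displaceable. For $n=2$ this proves a conjecture of Tonkonog--Vianna.
\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Historical context}

Entov and Polterovich \cite{EP03} attached a quasimorphism on $\wt{\Ham}(X)$ to each field factor of the quantum cohomology of a closed symplectic manifold $X$. Such a quasimorphism singles out a class of \textit{superheavy} subsets, none of which can be displaced by a Hamiltonian diffeomorphism \cite{EP09}. Two basic problems are to find how many of these quasimorphisms a given manifold carries, and which Lagrangians they detect; see \cite{Ent14}.

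Donaldson divisors are a natural place to study both problems. Biran's construction \cite{Bir01,Bir06} lifts a Lagrangian in a Donaldson divisor $\Sigma\subset X$ to a family of Lagrangian circle bundles in $X$, which moves from $\Sigma$ towards the skeleton as the radius grows. Borman \cite{Bor12} showed how to reduce quasimorphisms from $X$ to $\Sigma$. Kawamoto \cite{Kaw24} identified such a reduction with an Entov--Polterovich quasimorphism of $\Sigma$, assuming that a monotone torus and its monotone lift have superpotentials with non-degenerate critical points. This argument sees only one radius, the monotone one.

The other radii are already a problem for a conic in $\C P^2$. Here the lifts of the equator form a family of tori which ends at the skeleton $\R P^2$. The monotone member is superheavy over $\C$, while $\R P^2$ is superheavy over $\F_2$; see Wu \cite{Wu15}. The tori between the two have vanishing Floer homology over the usual Novikov fields. Tonkonog and Vianna \cite{TV18} proved that those sufficiently close to $\R P^2$ cannot be displaced from the Clifford torus, and they conjectured a positive answer to the first part of the following question.

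\begin{question}\label{question}
Are the tori between the monotone Chekanov torus and $\R P^2$ non-displaceable? Does $\C P^n$, $n\geq 2$, carry a continuum of Entov--Polterovich quasimorphisms with disjoint superheavy tori?
\end{question}

On several other manifolds such continua are known. Fukaya--Oh--Ohta--Ono found them on $S^2\times S^2$ and on certain blow-ups of $\C P^2$ by bulk deformation \cite{FOOO12,FOOO19}, Vianna extended this to $(\C P^1)^{2m}$ \cite{Via18}, and Borman obtained examples by reduction \cite{Bor13}. In $\C P^2$, bulk deformations do not detect the tori above \cite{TV18}.

A related problem is to find infinite-dimensional flats in Hofer's geometry. On $S^2$ they come from Lagrangian links \cite{CGHMSS,PS23}. Jo and Kang \cite{JK26} recently obtained quasi-flats from the Biran decomposition for a class of polarized manifolds. These are detected by the spectral norm, which is bounded on $\C P^n$ over any field.

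\subsection{Main results}

We answer Question \ref{question} affirmatively by carrying out the Entov--Polterovich construction over a new family of coefficient fields. The resulting quasimorphisms are homogeneous and Hofer--Lipschitz and have the Calabi property. We continue to call them Entov--Polterovich quasimorphisms.

Normalize $\C P^n$ so that a line has area $n+1$. A simple closed curve $\gamma\subset\C\setminus(-\infty,0]$ defines a \textit{Chekanov torus}
$$\{z\in\C^n\subset\C P^n:\ |z_1|=\dots=|z_n|,\ z_1\cdots z_n\in\gamma\}.$$
Up to Hamiltonian isotopy it depends only on the area $a$ of the Maslov two disks that it bounds in the affine chart, and $a$ takes all values in $(0,1+\frac1n)$. Nested curves give pairwise disjoint tori $\Theta_a$, of which $\Theta_1$ is the monotone one. For $n=2$ this is the family discussed above.

\begin{theox}\label{thm A}
Let $n\geq2$. The Chekanov torus $\Theta_a\subset\C P^n$ is non-displaceable if and only if $a\geq1$. For each $a\in[1,1+\frac1n)$ there is an Entov--Polterovich quasimorphism for which both $\Theta_a$ and the Clifford torus are superheavy.
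\end{theox}

The same phenomenon occurs on a large class of manifolds.

\begin{theox}\label{thm B}
Let $X$ be a closed monotone symplectic manifold satisfying one of the following conditions.
\begin{enumerate}
\item[(a)] $X$ is toric and $\dim X\geq4$.
\item[(b)] $X$ has a Donaldson divisor $\Sigma$ whose integral homology class is divisible by a prime, and some Lagrangian torus in $\Sigma$ lifts to a monotone torus whose superpotential has a non-degenerate critical point.
\item[(c)] $X$ contains a monotone Lagrangian torus whose superpotential has a non-degenerate critical point, some coordinate of which is not an algebraic unit.
\end{enumerate}
Then there are pairwise disjoint Lagrangian tori $K_s\subset X$ and Entov--Polterovich quasimorphisms $\mu_s$, $s\in[0,1]$, with the following properties.
\begin{enumerate}
\item $K_s$ is superheavy for $\mu_s$. In particular, it is non-displaceable.
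\item The $\mu_s$ are linearly independent, and their differences descend to Hofer--Lipschitz quasimorphisms on $\Ham(X)$.
\end{enumerate}
Moreover, the additive group $C_c^\infty((0,1))$, with the oscillation norm, embeds isometrically as a subgroup of $\Ham(X)$, with Hofer's norm.
\end{theox}

Condition (b) holds in the setting of \cite{Kaw24} whenever the class of the divisor is not primitive.

In $\C P^2$ we find infinitely many such families. For each Markov triple $(m_1,m_2,m_3)$, Vianna \cite{Via16} constructed an almost toric fibration over a triangle with vertices labelled by the $m_i$. Its central fiber is a monotone torus, and there is one node on each segment from the center to a vertex.

\begin{theox}\label{thm C}
If $m_i>1$, then every smooth fiber over the segment from the center to the $i$-th node is superheavy for some Entov--Polterovich quasimorphism, and hence non-displaceable.
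\end{theox}

\begin{remark}
All three theorems follow from Theorem \ref{thm D}, which locates a superheavy torus in terms of the $p$-adic valuations of a critical point. Its statement uses notions from Section \ref{prelim}.
\end{remark}

\subsection{Strategy}

The superpotential of $\Theta_1\subset\C P^2$ is
$$W(u,w)=u+\frac{(1+w)^2}{u^2w},$$
and $(2,1)$ is a critical point. The torus $\Theta_a$ bounds the same disks with different areas, so its potential is $T\cdot W(T^{a-1}u,w)$. Its Floer homology would be non-zero for the local system
$$(u,w)=(2\,T^{1-a},\,1).$$
For the sums in Floer theory to converge, the holonomy must have valuation zero. In the usual Novikov field this forces $a=1$. However, the counts of curves are integers, so convergence only requires that integers have \textit{non-negative} valuation. We may therefore declare that the number $2$ has valuation $a-1$, and the local system becomes admissible.

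In Section \ref{prelim} we check that spectral invariants and quasimorphisms exist over such fields. In Section \ref{proofs} we prove that the superheavy torus moves along a straight line as the valuation is rescaled. In Section \ref{examples} we find the required critical points. For a Donaldson divisor, the prime in condition (b) prevents the coordinates of a critical point from all being units.

Several ingredients come from earlier work. Moving a Lagrangian while keeping its holomorphic disks is Fukaya's trick \cite{Fuk10}, which was applied to isotopies with linear flux in \cite{STV}. Locating non-displaceable fibers by the valuations of critical points is due to Fukaya--Oh--Ohta--Ono \cite{FOOO10}. The relevance of the prime $2$ for $\Theta_a$ is visible in the $\Z/8$ coefficients of \cite{TV18}, and the dependence of spectral invariants on the ground ring is studied in \cite{KS23}. Kartal \cite{Kar} used $p$-adic fields in Floer theory for a different purpose. The new step here is to measure divisibility by a prime on the same scale as symplectic area, and to vary the ratio of the two.

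\section{Preliminaries}\label{prelim}

Throughout, $(X,\omega)$ is a closed connected symplectic manifold of dimension $2n$, with $\omega=\kappa c_1$ on $\pi_2(X)$ for some $\kappa>0$. We write $\Mas$ for the Maslov index. Lagrangian tori carry the spin structure of a translation-invariant framing. We take as known the constructions, over the integers, of Hamiltonian Floer theory on $X$ and of the pearl complex of a monotone Lagrangian.

\subsection{Coefficient fields}

A \textit{valuation} is a homomorphism $v:\Qb^*\to\R$ with $v(a+b)\geq\min\{v(a),v(b)\}$, where $v(0)=\infty$. It is either trivial or a positive multiple of an extension of a $p$-adic valuation. If $v$ is a valuation, so is $sv$ for all $s\geq0$. Integers have non-negative valuation. An element of $\Qb^*$ is an algebraic unit exactly when all valuations vanish on it.

Extend $v$ to finite sums with distinct real exponents by
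$$v\Big(\sum_i a_iT^{\lambda_i}\Big)=\min_i\,\big(v(a_i)+\lambda_i\big).$$
This extension is additive on products: in each factor, consider the term of least exponent among those attaining the minimum. It therefore extends to the field of fractions. We denote the completion of that field by $\Lambda_v$. For the trivial valuation, $\Lambda_v$ is the usual Novikov field over $\Qb$. In general,
\begin{equation}\label{converge}
\sum_i\pm\lambda_i\ \text{ converges in $\Lambda_v$, in any order, whenever } v(\lambda_i)\to+\infty .
\end{equation}

\subsection{Spectral invariant theory}

Fix a character $\chi:H_2(X;\Z)\to\Qb^*$ and a valuation $v$ with $v\circ\chi=0$. A non-trivial $\chi$ will be needed only for Theorem \ref{thm B}(a).

Let $QH(X,\chi)$ be the quantum cohomology over $\Qb$ in which a sphere of class $A$ has weight $\chi(A)$. Let $QH(X,\chi;\Lambda_v)$ be the version over $\Lambda_v$ with weight $\chi(A)T^{\omega(A)}$. Multiplying classes of degree $d$ by $T^{-\kappa d/2}$ gives a ring isomorphism
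\begin{equation}\label{rescale}
QH(X,\chi)\otimes\Lambda_v\simeq QH(X,\chi;\Lambda_v),
\end{equation}
which we use without further mention. The Poincar\'e pairing is denoted by $\langle-,-\rangle$.

For a non-degenerate Hamiltonian $H$, a capped orbit $(x,w)$ has action
$$\A_H(x,w)=\int_0^1H_t(x(t))\,dt-\int w^*\omega .$$
Let $CF(H)$ be the $\Lambda_v$-vector space spanned by the capped orbits, modulo the relations $(x,w\#A)=\chi(A)T^{\omega(A)}(x,w)$. It is finite-dimensional, and it is obtained from the integral Floer complex by extension of scalars. For distinct orbits $x_i$, put
$$\lev\Big(\sum_i\lambda_i\,(x_i,w_i)\Big)=\max_i\,\big(\A_H(x_i,w_i)-v(\lambda_i)\big).$$
This is independent of the cappings, and $\exp\circ\lev$ is a non-Archimedean norm. For a non-zero $\xi\in QH(X,\chi;\Lambda_v)$, let $c(\xi,H)$ be the infimum of the levels of the cycles representing $PSS(\xi)$. It is finite, since subspaces of a finite-dimensional normed space over a complete field are closed. We write $\overline H_t=-H_{1-t}$.

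\begin{prop}\label{axioms}
The function $c$ extends to all Hamiltonians and has the following properties.
\begin{enumerate}
\item $c(\lambda\xi,H)=c(\xi,H)-v(\lambda)$ for $\lambda\in\Lambda_v^*$.
\item $\int_0^1\min(H_t-G_t)\,dt\leq c(\xi,H)-c(\xi,G)\leq\int_0^1\max(H_t-G_t)\,dt$.
\item For mean-normalized $H$, $c(\xi,H)$ depends only on $\xi$ and on the element of $\wt\Ham(X)$ generated by $H$.
\item $c(\xi*\xi',H\#G)\leq c(\xi,H)+c(\xi',G)$.
\item $c(\xi,H)=\sup\{-v(\langle\xi,\xi'\rangle)-c(\xi',\overline H):\ \langle\xi,\xi'\rangle\neq0\}$.
\item $c(1,H)$ is bounded above on Hamiltonians supported in a fixed displaceable compact set.
\end{enumerate}
\end{prop}

\begin{proof}
Property 1 is immediate. Next, suppose that a map of integral complexes raises the action by at most $C$. Since integers have non-negative valuation, its extension to $\Lambda_v$ raises the level by at most $C$. The same holds for bilinear maps. Applied to continuation maps and pair-of-pants products \cite{Sch00,Oh05}, this gives 2, the extension to degenerate Hamiltonians, and 4. Two normalized non-degenerate Hamiltonians generating the same element of $\wt\Ham(X)$ are related, in both directions, by continuation maps which do not raise the action \cite{Ush13}. This gives 3.

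Reversing capped orbits identifies $CF(\overline H)$ with the dual of the normed complex $CF(H)$. Under the PSS maps, the induced pairing on homology is the Poincar\'e pairing \cite{EP03}. On a finite-dimensional normed space over a complete non-Archimedean field, a functional on a subspace extends with an arbitrarily small increase in norm. Hence the induced norms on the two homology groups are dual to each other, which is 5.

Finally, an integral cycle of action at most $C$ has level at most $C$. Thus $c(1,H)$ is at most the ordinary spectral invariant of the unit in the integral complex. The usual displacement argument \cite{Sch00,EP03} bounds the latter. It applies over $\Z$ because a non-degenerate Hamiltonian on $X$ has discrete action spectrum. This gives 6.
\end{proof}

\subsection{Entov--Polterovich quasimorphisms and superheaviness}

We call an idempotent $e\in QH(X,\chi)$ a \textit{field idempotent} if $e*QH(X,\chi)$ is one-dimensional. For such an $e$, define
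$$\mu(H)=\lim_{k\to\infty}\frac{c(e,H^{\#k})}{k}.$$
The limit exists by Proposition \ref{axioms}(2),(4). Using mean-normalized Hamiltonians, we also regard $\mu$ as a function on $\wt\Ham(X)$. The next proof is the argument of \cite{EP03}.

\begin{prop}\label{qm}
The function $\mu$ is a homogeneous quasimorphism. It satisfies the inequalities of Proposition \ref{axioms}(2). It has the Calabi property: $\mu(H)=0$ if $H$ has displaceable support.
\end{prop}

\begin{proof}
Suppose $\langle e,\xi\rangle\neq0$ and write $e*\xi=\lambda e$. Then $\langle e,\xi\rangle=\lambda\langle e,e\rangle$, and
$$c(\xi,\overline H)\geq c(e*\xi,\overline H)-c(e,0)=c(e,\overline H)-v(\lambda)-c(e,0).$$
By duality,
$$c(e,H)+c(e,\overline H)\leq D:=c(e,0)-v(\langle e,e\rangle).$$
Together with the triangle inequality, this shows that $c(e,-)$ is a quasimorphism of defect at most $D$. Its homogenization is $\mu$. In particular $\mu(\overline H)=-\mu(H)$. We may compute $\mu$ using $k$-fold concatenations of $H$, so $\mu$ inherits property 2. If $H$ has displaceable support, then $c(e,-)\leq c(1,-)+c(e,0)$ and property 6 give $\mu(H)\leq0$ and $\mu(\overline H)\leq0$.
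\end{proof}

We call $\mu$ the \textit{Entov--Polterovich quasimorphism of $e$ over $\Lambda_v$}. A compact set $K$ is \textit{superheavy} for $\mu$ if $\min_KH\leq\mu(H)\leq\max_KH$ for all autonomous $H$. Two superheavy sets intersect. Since $\mu$ is invariant under conjugation, superheavy sets are non-displaceable.

\subsection{Superpotentials and the pearl complex}\label{pearl}

Let $L\subset X$ be a monotone Lagrangian torus. For $\beta\in H_2(X,L;\Z)$ of Maslov index two, let $n_\beta\in\Z$ be the signed number of holomorphic disks of class $\beta$ through a generic point of $L$. A character $y:H_2(X,L;\Z)\to\Qb^*$ is \textit{critical} if
\begin{equation}\label{critical}
\sum_\beta n_\beta\,y(\beta)\,\partial\beta=0\quad\text{in }H_1(L;\Qb).
\end{equation}
A point $z\in H^1(L;\Qb^*)$ defines the character $y(\beta)=z^{\partial\beta}$. This character is critical exactly when $z$ is a critical point of the superpotential $W_L(z)=\sum n_\beta z^{\partial\beta}$.

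Let $\chi$ be the restriction of $y$ to $H_2(X;\Z)$. Let $QH(L,y)$ be the homology of the pearl complex in which a trajectory of class $\beta$ has weight $y(\beta)$. We use the following two results.

\begin{prop}\label{known}
\begin{enumerate}
\item \textup{(\cite{BC09}, \cite[Proposition 3.3.1]{BC12})} There is a unital ring homomorphism $\CO:QH(X,\chi)\to QH(L,y)$. If $y$ is critical, then $QH(L,y)\neq0$.
\item \textup{(\cite[Proposition 5.3]{San21})} If $y$ is defined by a non-degenerate critical point of $W_L$, then some field idempotent $e$ satisfies $\CO(e)\neq0$.
\end{enumerate}
\end{prop}

These results are usually stated over $\C$ or over its Novikov field. By monotonicity, the Novikov variable can be removed or inserted as in \eqref{rescale}. Isolated critical points and idempotents are defined over $\Qb$, so the statements above follow. For the same reason, a non-zero class $\CO(e)$ remains non-zero over each $\Lambda_v$, with the weights $y(\beta)T^{\omega(\beta)}$. Note also that if $y$ is critical and $QH(X,\chi)$ is semisimple, then part 1 already provides a field idempotent with $\CO(e)\neq0$.

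A \textit{chart centered at $L$} is a symplectic embedding of $(T^n\times U,\sum dp_i\wedge dq_i)$ in $X$ which sends $T^n\times\{0\}$ to $L$. Here $T^n=\R^n/\Z^n$, and $U$ is an open neighborhood of $0$ in $\R^n=H^1(L;\R)$. We write $L_b$ for the image of $T^n\times\{b\}$.

\subsection{Donaldson divisors and Biran decomposition}\label{biran}

Let $\Sigma\subset X$ be a Donaldson divisor in the sense of \cite{Kaw24}, and scale $\omega$ so that $PD[\Sigma]=[\omega]$. By \cite{Bir01}, the complement of the skeleton is a disk bundle $\pi:\{\rho<1\}\to\Sigma$, on which
$$\omega=(1-\rho)\,\pi^*\omega_\Sigma+d\rho\wedge\alpha .$$
Here $\rho$ is the squared radius. The connection form $\alpha$ has integral one over each fiber circle and satisfies $d\alpha=-\pi^*\omega_\Sigma$. A \textit{lift} of a Lagrangian $L\subset\Sigma$ is a Lagrangian $\wt L=\pi^{-1}(L)\cap\{\rho=\rho_0\}$. The fiber disks bounded by $\wt L$ have area $\rho_0$ and Maslov index two.

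\section{Proofs}\label{proofs}

\subsection{Statement of the main result}

\begin{theox}\label{thm D}
Let $L\subset X$ be a monotone Lagrangian torus, $y$ a critical character, and $e\in QH(X,\chi)$ a field idempotent with $\CO(e)\neq0$. Suppose that a valuation $v$ and a class $b\in H^1(L;\R)$ satisfy
\begin{equation}\label{balance}
v(y(\beta))=\langle b,\partial\beta\rangle\quad\text{for all }\beta\in H_2(X,L;\Z).
\end{equation}
Let $\mu_s$ be the Entov--Polterovich quasimorphism of $e$ over $\Lambda_{sv}$. Take any chart centered at $L$ whose base contains the segment $[0,b]$. Then, for all $s\in[0,1]$ and all Hamiltonians $H$,
\begin{equation}\label{control}
\int_0^1\min_{L_{sb}}H_t\,dt\ \leq\ \mu_s(H)\ \leq\ \int_0^1\max_{L_{sb}}H_t\,dt .
\end{equation}
If $b\neq0$, then all the conclusions of Theorem \ref{thm B} hold with $K_s=L_{sb}$.
\end{theox}

Condition \eqref{balance} implies $v\circ\chi=0$, so $\mu_s$ is defined. We may multiply $v$ and $b$ by a small positive constant, so Weinstein's neighborhood theorem always supplies a suitable chart.

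\subsection{Moving the torus}

The following is a form of Fukaya's trick which is valid along the whole segment; compare \cite{Fuk10,STV}.

\begin{lemma}\label{tame}
There is a diffeomorphism $\psi$ of $X$, isotopic to the identity, such that $\psi(L)=L_b$ and some almost complex structure is tamed by both $\omega$ and $\omega':=\psi_*\omega$. For $\beta\in H_2(X,L_b;\Z)$, we have
\begin{equation}\label{flux}
\omega(\beta)=\omega'(\beta)+\langle b,\partial\beta\rangle .
\end{equation}
\end{lemma}

\begin{proof}
We may assume $b\neq0$. Choose real linear coordinates $p$ in which $b=(1,0,\dots,0)$, and let $q$ be the dual coordinates on the universal cover of $T^n$. There is a function $g\in C_c^\infty(U)$ with $g(0)=1$ and $\partial_1g>-1$. For example, multiply a suitable function of $p_1$ supported in $(-\varepsilon,1+\varepsilon)$ by a bump function of the other variables. Put
$$\psi(q,p)=(q,\,p+g(p)b),$$
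and extend $\psi$ by the identity. Replacing $g$ by $tg$ gives an isotopy to the identity. Under this isotopy a loop $\delta\subset L$ sweeps out area $\langle b,\delta\rangle$, which proves \eqref{flux}.

We have $\psi^*\omega=\omega+dg\wedge dq_1$. Near the support of $g$, define an $\omega$-compatible structure by $J\partial_{p_1}=\partial_{q_1}$ and $J\partial_{p_j}=N\partial_{q_j}$ for $j>1$. Extend it to an $\omega$-compatible structure on $X$. Let $V_j$ be the component of a vector $V$ in the $j$-th coordinate plane. In the metric $\omega(-,J-)$,
$$\psi^*\omega(V,JV)\geq(1+\partial_1g)|V_1|^2+\sum_{j>1}|V_j|^2-N^{-1/2}\sum_{j>1}|\partial_jg|\,|V_1|\,|V_j| .$$
For large $N$ this is positive when $V\neq0$. Then $\psi_*J$ is tamed by $\omega'$ and by $\omega$.
\end{proof}

\subsection{The action estimate}

\begin{prop}\label{estimate}
In the setting of Theorem \ref{thm D}, let $\xi\in QH(X,\chi)$ satisfy $\CO(\xi)\neq0$. There is a constant $C$ such that the spectral invariant over $\Lambda_v$ satisfies, for all $H$,
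$$c(\xi,H)\geq\int_0^1\min_{L_b}H_t\,dt-C .$$
\end{prop}

\begin{proof}
By continuity, we may assume that $H$ is non-degenerate and has no one-periodic orbit contained in $L_b$. Put $m(H)=\int_0^1\min_{L_b}H_t\,dt$.

\medskip\noindent\textit{Step 1: the weights.}
The map $\psi$ identifies $(X,\omega,L)$ with $(X,\omega',L_b)$, so $L_b$ is monotone for $\omega'$. The structures tamed by both forms make up a non-empty open set. Choose a generic $J$ in it. Let $\mathcal C$ be the pearl complex of $(X,\omega',L_b)$ over $\Lambda_v$, defined by $J$ and the weights
$$\mathrm{wt}(\beta)=y(\beta)\,T^{\omega'(\beta)} .$$
By Section \ref{pearl}, $\CO(\xi)$ is a non-zero class in $H(\mathcal C)$. By \eqref{balance} and \eqref{flux},
\begin{equation}\label{key}
v(\mathrm{wt}(\beta))=\langle b,\partial\beta\rangle+\omega'(\beta)=\omega(\beta).
\end{equation}
Thus the weights of the monotone theory measure area for the original form $\omega$.

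\medskip\noindent\textit{Step 2: a chain map $\theta:CF(H)\to\mathcal C$.}
We follow the construction of Albers \cite{Alb05} and Biran--Cornea \cite{BC09}. Consider solutions $u:(-\infty,0]\times S^1\to X$ of Floer's equation for $(\omega,H)$ which are asymptotic to an orbit $x$ and have boundary on $L_b$. We use a generic domain-dependent $\omega$-tame structure which equals $J$ near the boundary. The coefficient of a critical point $q$ in $\theta(x,w)$ counts the rigid configurations consisting of such a $u$ and a pearly trajectory from $u(0,0)$ to $q$. A configuration has weight $\pm\mathrm{wt}(\beta)$, where $\beta$ is the sum of $[w\#u]$ and the classes of the pearls.

In the cited construction, monotonicity of the Lagrangian has two uses. We check both in our situation.

The first is to exclude bubbling. Since $\omega'$ tames $J$, every non-constant $J$-holomorphic disk on $L_b$ has Maslov index at least two. Since $X$ is monotone, every non-constant sphere has positive Chern number. The pearls are those of the monotone triple $(X,\omega',L_b)$, so the transversality results of \cite{BC09} apply to them. The half-cylinders are made regular by the domain-dependent structure. Suppose that a limit of configurations in a moduli space of dimension at most one contains a sphere bubble, or a disk bubble which is not part of the string of pearls. Deleting the bubble lowers the expected dimension by at least two, which is impossible. The remaining degenerations are the usual ones: Floer breaking, Morse breaking, and the appearance of a node in the string. The last is cancelled by a gradient segment of length zero.

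The second use is to make the counts finite. Here we use instead the energy identity
$$0\leq E(u)=\A_H(x,w)-\int_0^1H_t(u(0,t))\,dt+\omega([w\#u]).$$
The pearls have positive $\omega$-area, so a bound on $\omega(\beta)$ bounds the energy of every component. By Gromov--Floer compactness, only finitely many rigid configurations have $\omega(\beta)$ below a given bound. By \eqref{key} and \eqref{converge}, the sums defining $\theta$ converge. The one-dimensional moduli spaces, taken class by class, show that $\theta$ is a chain map.

Now glue a PSS plane to $u$ and turn off the Hamiltonian term in a one-parameter family. Keep the almost complex structure $\omega$-tame and equal to $J$ near the boundary, and end with $J$ itself. In this family the energy is at most $\omega(\beta)$ plus a constant, so the two preceding paragraphs apply again. At the end of the family we count $J$-holomorphic disks with an interior constraint, followed by a pearly trajectory. This count is the closed-open map of $(X,\omega',L_b)$. Hence $\theta\circ PSS=\CO$ on homology.

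\medskip\noindent\textit{Step 3: levels.}
On $\mathcal C$, put $\lev(\sum\lambda_qq)=\max_q(-v(\lambda_q))$. The energy identity gives $\omega(\beta)\geq m(H)-\A_H(x,w)$ for every configuration counted by $\theta$. By \eqref{key}, $\theta$ lowers the level by at least $m(H)$. Since $\mathcal C$ is finite-dimensional and $\CO(\xi)\neq0$, the cycles representing $\CO(\xi)$ have level at least some constant $-C$, which does not depend on $H$. Therefore every cycle representing $PSS(\xi)$ has level at least $m(H)-C$.
\end{proof}

\begin{remark}
The proof does not use the idempotent $e$. Taking $\xi=1$ and applying Proposition \ref{axioms}(6), we see that $L_b$ is non-displaceable for any critical character satisfying \eqref{balance}.
\end{remark}

\subsection{Hamiltonian loops}

\begin{lemma}\label{loops}
The restriction of $\mu_s$ to $\pi_1(\Ham(X))$ does not depend on $s$.
\end{lemma}

\begin{proof}
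Let $G$ be a normalized Hamiltonian generating a loop. By \cite{Sei97}, the loop induces an isomorphism between the integral Floer complexes of $H$ and $G\#H$, which shifts the action and the degree by constants. On homology, this is multiplication by a homogeneous unit of the integral quantum cohomology. Let $\mathcal O\subset\Qb$ be the valuation ring of $v$. It contains the values of $\chi$. Using \eqref{rescale}, we obtain a number $\lambda\in\R$ and a unit $S$ of the ring $QH(X,\chi)$ with coefficients in $\mathcal O$, both independent of $s$, such that over $\Lambda_{sv}$
$$c(e,G^{\#k})=c(T^{k\lambda}S^k*e,0).$$
Write $S*e=\epsilon e$. Both $\epsilon$ and $\epsilon^{-1}$ are eigenvalues of matrices over $\mathcal O$, so $v(\epsilon)=0$. Thus $c(e,G^{\#k})=c(e,0)-k\lambda$, and $\mu_s(G)=-\lambda$.
\end{proof}

\subsection{Completing the proof}

\begin{proof}[Proof of Theorem \ref{thm D}]
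The pair $(sv,sb)$ satisfies \eqref{balance}. Apply Proposition \ref{estimate} for this pair to $\xi=e$ and to the $k$-fold concatenation of $H$. Dividing by $k$ and letting $k\to\infty$ gives the first inequality of \eqref{control}. The second follows from $\mu_s(\overline H)=-\mu_s(H)$. In particular, $L_{sb}$ is superheavy for $\mu_s$.

Assume $b\neq0$. A mean-normalized function can take arbitrary constant values on finitely many of the disjoint tori $L_{sb}$. Hence the $\mu_s$ are linearly independent. By Lemma \ref{loops}, $\mu_s-\mu_{s'}$ vanishes on the central subgroup $\pi_1(\Ham(X))$, so it descends to $\Ham(X)$. By Proposition \ref{qm}, it is $1$-Lipschitz for Hofer's metric.

Use the coordinates of Lemma \ref{tame}. Let $\eta(p_2,\dots,p_n)$ be a function with small support, values in $[0,1]$ and $\eta(0)=1$. For $h\in C_c^\infty((0,1))$, put $H_h=h(p_1)\,\eta$. These functions Poisson commute, so $h\mapsto\phi^1_{H_h}$ is a homomorphism. By \eqref{control}, $\mu_s(H_h)=h(s)$. Therefore
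$$\osc h=\sup_{s,s'}\,(\mu_s-\mu_{s'})(\phi^1_{H_h})\leq\|\phi^1_{H_h}\|_{\mathrm{Hof}}\leq\osc H_h=\osc h ,$$
and the homomorphism is isometric.
\end{proof}

\section{Examples}\label{examples}

We now deduce Theorems \ref{thm A}, \ref{thm B} and \ref{thm C} from Theorem \ref{thm D}.

\subsection{Non-units and Donaldson divisors}

\begin{proof}[Proof of Theorem \ref{thm B}(c)]
Let $z$ be the critical point. Choose a valuation $v$ which does not vanish on all its coordinates. Then $y(\beta)=z^{\partial\beta}$ satisfies \eqref{balance} with $b=v(z)\neq0$. Proposition \ref{known}(2) provides the idempotent. After rescaling $v$, Theorem \ref{thm D} applies.
\end{proof}

\begin{lemma}\label{fiber}
Let $\wt L$ be a monotone torus lifted from a Donaldson divisor $\Sigma$, and let $F$ be the class of the fiber disk. Then
$$\sum_\beta n_\beta\,(\Sigma\cdot\beta)\,z^{\partial\beta}=\pm z^{\partial F}.$$
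\end{lemma}

\begin{proof}
We use the notation of Section \ref{biran}. Choose a compatible $J$ which, near $\{\rho\leq\rho_0\}$, is standard on the fibers, preserves the horizontal distribution and makes $\pi$ holomorphic. For $0<t<\rho_0$, choose a non-decreasing function $g$ which equals $t$ near $0$ and equals $\rho$ near and beyond $\rho_0$. The form
$$\omega_t=(1-g(\rho))\,\pi^*\omega_\Sigma+g'(\rho)\,d\rho\wedge\alpha$$
is closed and extends by $\omega$ to $X$. The difference $\omega-\omega_t$ is supported in $\{\rho<\rho_0\}$ and has integral $t$ over each fiber. Thus it represents $t$ times the Thom class.

Let $u$ be a $J$-holomorphic disk of Maslov index two. By monotonicity its area is $\rho_0$, and by positivity of intersections $\Sigma\cdot u\geq0$. Let $B=u^{-1}(\{\rho\leq\rho_0\})$. Then
$$\rho_0-t\,(\Sigma\cdot u)=\int u^*\omega_t\ \geq\ (1-\rho_0)\int_Bu^*\pi^*\omega_\Sigma+\int_{D^2\setminus B}u^*\omega ,$$
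and both integrands on the right are non-negative. Suppose $\Sigma\cdot u>0$ and let $t\to\rho_0$. We find that $\Sigma\cdot u=1$, that $B$ is the whole disk, and that $\pi\circ u$ is constant. So $u$ is a fiber disk.

Fiber disks are regular, because their linearized problem is an extension of the trivial problem $(T_x\Sigma,T_xL)$ by a rank one problem of Maslov index two. Exactly one passes through each point of $\wt L$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm B}(b)]
Write $PD[\Sigma]=pD$, with $p$ prime and $D\in H^2(X;\Z)$. Since $\wt L$ misses $\Sigma$ and $H^2(\wt L;\Z)$ is torsion-free, $D$ lifts to a class $\wt D\in H^2(X,\wt L;\Z)$. Then $\Sigma\cdot\beta=p\,\wt D(\beta)+\langle\delta,\partial\beta\rangle$ for some $\delta\in H^1(\wt L;\Z)$. At a critical point $z$, Lemma \ref{fiber} and \eqref{critical} give
$$\pm z^{\partial F}=p\sum_\beta n_\beta\,\wt D(\beta)\,z^{\partial\beta}.$$
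If all coordinates of $z$ were algebraic units, then $1/p$ would be an algebraic integer. Hence condition (c) holds.
\end{proof}

\begin{example}
The hyperplane section of the quadric $Q^n$, $n\geq2$, is primitive, but condition (c) still holds. The Gelfand--Zeitlin torus used in \cite{Kaw24} has superpotential \cite{Kim}
$$\frac1{z_n}+\frac{z_n}{z_{n-1}}+\dots+\frac{z_2}{z_1}+2z_2+z_1z_2 .$$
Its positive real critical point is non-degenerate, by convexity in logarithmic coordinates. It has $z_1=1$ and $z_n=4^{-1/n}$, and the latter is not a unit.
\end{example}

\subsection{Chekanov tori in toric manifolds}\label{toric}

Let $X$ be a monotone toric manifold with $n\geq2$, scaled so that $[\omega]=c_1$. Its moment polytope is cut out by the functions $\ell_i=\langle\nu_i,-\rangle+1$, $1\leq i\leq m$, which we also regard as functions on $X$. We use the complex structure given by the quotient construction, with toric divisors $D_i=\{\ell_i=0\}$.

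Fix a vertex, and number the facets so that it is $\{\ell_1=\dots=\ell_n=0\}$. In this section, $k$ runs from $1$ to $n$ and $j$ runs from $n+1$ to $m$. Write
$$\nu_j=\sum_k\nu_{jk}\nu_k,\qquad d_j=-\sum_k\nu_{jk}.$$
At the vertex $\ell_j=1+d_j$, so $d_j\geq0$. Let $z_1,\dots,z_n$ be the coordinates of the affine chart $\C^n=X\setminus\bigcup_jD_j$. The order of $z_k$ along $D_j$ is $\nu_{jk}$. Put $f=z_1\cdots z_n$, and let $\Sigma$ be the closure of $\{f=1\}$. Then
\begin{equation}\label{divisors}
\dv(f)=\sum_kD_k-\sum_jd_jD_j,\qquad\dv(f-1)=\Sigma-\sum_jd_jD_j .
\end{equation}

Let $T'\subset T^n$ be the subtorus preserving $f$. The set $Y=\{\ell_1=\dots=\ell_n\}\cap(\C^*)^n$ is a level of its moment map on $(\C^*)^n$. If $t$ is the common value of the $\ell_k$ on $Y$, then $\ell_j=1+(1-t)d_j$. So $t$ ranges over $(0,\tau)$, where $\tau=1+1/\max_jd_j$. On $Y$, $|f|^2$ is a constant multiple of $t^n/\prod_j\ell_j^{d_j}$, which increases from $0$ to $\infty$. Thus $f$ identifies $Y/T'$ with $\C^*$, and the reduced form has total area $\tau$.

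Identify $\C\setminus(-\infty,0]$ symplectically with a round disk of area $\tau$, centered at the point $1$. Let $\gamma_a$ be the circle enclosing area $a$, and define the Lagrangian torus
$$\Theta_a=Y\cap f^{-1}(\gamma_a),\qquad 0<a<\tau .$$
Let $b_0\in H^1(\Theta_1;\Z)$ be the winding number of $f-1$.

\begin{lemma}\label{chart}
The torus $\Theta_1$ is monotone, and $\Mas(\beta)=2(\Sigma+\sum_jD_j)\cdot\beta$. For $1\leq a<\tau$, there is a chart centered at $\Theta_1$ whose base contains $[0,(a-1)b_0]$ and whose fiber over $(a-1)b_0$ is $\Theta_a$.
\end{lemma}

\begin{proof}
By \eqref{divisors}, the meromorphic form
$$\frac{dz_1\wedge\dots\wedge dz_n}{f-1}=d\log z_1\wedge\dots\wedge d\log z_{n-1}\wedge d\log(f-1)$$
has divisor $-\Sigma-\sum_jD_j$. Up to a constant, its phase on $\Theta_1$ is that of $\dot\gamma_1/(\gamma_1-1)$, which is null-homotopic. This gives the index formula.

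The group $H_2(X,\Theta_1)$ is generated by spheres, by disks in $\C^n$ bounded by orbits of circles in $T'$, and by a lift to $Y$ of the disk bounded by $\gamma_1$. Disks of the second kind have area and index zero. The last disk has area one and index two. So $\Theta_1$ is monotone.

The tori $\Theta_a$ are regular fibers of the integrable system formed by the functions $\ell_k-\ell_n$ and the parameter $a$, viewed as a function of $f$. On $Y$, the form $\omega$ is the pull-back of the reduced form. Hence the flux from $\Theta_1$ to $\Theta_a$ is $(a-1)b_0$. The action coordinates therefore embed this compact path of fibers as a straight segment, and they also embed a contractible neighborhood of it. The Arnold--Liouville theorem gives the chart.
\end{proof}

The superpotentials of such tori are known from Auroux \cite{Aur07} and Pascaleff--Tonkonog \cite{PT20}. We need the relative classes of the disks, so we repeat Auroux's computation in this generality.

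\begin{prop}\label{disks}
The holomorphic disks of Maslov index two through a given point of $\Theta_1$ are the following.
\begin{enumerate}
\item One disk which meets $\Sigma$ once and misses all the $D_i$.
\item For each $j$ and each map $\iota:\{1,\dots,d_j\}\to\{1,\dots,n\}$, one disk which meets $D_j$ once, meets each $D_k$ exactly $\#\iota^{-1}(k)$ times, and misses $\Sigma$ and the other toric divisors.
\end{enumerate}
All of them are regular and count positively.
\end{prop}

\begin{proof}
The torus is given by the conditions $f\in\gamma_1$ and $|z_k|=r_k(f)$ for $k<n$, where the $r_k$ are smooth positive functions. A meromorphic function on the disk with prescribed zeros, poles and boundary modulus exists, and it is unique up to a constant of modulus one. Hence $f\circ u$ and the divisors of the functions $z_k\circ u$ determine exactly one disk $u$ through the given point. By Lemma \ref{chart}, a Maslov two disk meets exactly one of $\Sigma,D_{n+1},\dots,D_m$, with multiplicity one.

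If $u$ meets $\Sigma$, then $f\circ u$ maps the disk biholomorphically onto the inside of $\gamma_1$. No coordinate vanishes, and we obtain the first disk.

Suppose $u(0)\in D_j$. By \eqref{divisors}, $f\circ u$ omits the value $1$ and has a pole of order $d_j$ at $0$, and no other pole. If $d_j=0$, then $f\circ u$ is constant, and we obtain one disk. If $d_j>0$, then $f\circ u$ is a cover of degree $d_j$ of the outside of $\gamma_1$, totally ramified over $\infty$. Such a cover is unique once the image of the boundary marked point is fixed. It has $d_j$ simple zeros, and each is a zero of exactly one coordinate $z_k$. This choice is the map $\iota$. Every choice occurs, since the vector of orders of the coordinates at $0$ is $\nu_j$.

It remains to check regularity and signs. Suppose that $f\circ u$ is non-constant. Then $du$ and the infinitesimal action of $T'$ define a holomorphic map of bundle pairs
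$$(TD^2,T\partial D^2)\oplus(\C^{n-1},\R^{n-1})\longrightarrow(u^*TX,u^*T\Theta_1).$$
It is an isomorphism along the boundary, and both sides have Maslov index two. Hence it is an isomorphism everywhere. The induced framing of $T\Theta_1$ along the boundary is homotopic to an invariant one. Thus the framed linearized problem is that of a basic disk on a product torus, which is regular and counts positively \cite{Cho04}.

If $f\circ u$ is constant, then $u$ is tangent to the orbits of the complexified circle $\nu_j$, which lies in $T'_{\C}$. Using a complement of this circle in $T'$, the same argument identifies $u^*\ker df$. The quotient is the trivial pair, via $df$, and the conclusion is unchanged.
\end{proof}

Let $R=\{\eta\in\Z^m:\sum_i\eta_i\nu_i=0\}$. On $R\otimes\Qb$ we have
\begin{equation}\label{relations}
\eta_k=-\sum_j\nu_{jk}\eta_j,\qquad\sigma:=\sum_k\eta_k=\sum_jd_j\eta_j .
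\end{equation}

\begin{lemma}\label{character}
Let $\eta\in R\otimes\Qb$, and suppose that $\sigma$ and all the $\eta_i$ are non-zero. Then
$$y_\eta(\beta)=\sigma^{\langle b_0,\partial\beta\rangle}\prod_i\eta_i^{\,D_i\cdot\beta}$$
is a critical character of $\Theta_1$. If $v(\eta_i)=0$ for all $i$, then it satisfies \eqref{balance} with $b=v(\sigma)\,b_0$.
\end{lemma}

\begin{proof}
The first disk of Proposition \ref{disks} has $\langle b_0,\partial\beta\rangle=1$ and weight $\sigma$. The disks meeting $D_j$ have $\langle b_0,\partial\beta\rangle=-d_j$. Their weights add up to $\eta_j$, and their weights multiplied by $D_k\cdot\beta$ add up to $d_j\eta_j\eta_k/\sigma$.

The space $H^1(\Theta_1;\Q)$ is spanned by $b_0$ and the winding numbers of the $z_k$. The winding number of $z_k$ along $\partial\beta$ is $D_k\cdot\beta+\sum_j\nu_{jk}D_j\cdot\beta$. Pairing the left side of \eqref{critical} with these classes gives
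$$\sigma-\sum_jd_j\eta_j\qquad\text{and}\qquad\frac{\eta_k}{\sigma}\sum_jd_j\eta_j+\sum_j\nu_{jk}\eta_j .$$
Both vanish by \eqref{relations}. The last assertion is immediate.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm B}(a)]
We look for $\eta$ and $v$ such that $v(\eta_i)=0$ for all $i$, $0<v(\sigma)<\infty$, and $QH(X,\chi_\eta)$ is semisimple, where $\chi_\eta(A)=\prod_i\eta_i^{D_i\cdot A}$. Lemma \ref{character}, Section \ref{pearl} and Theorem \ref{thm D} then finish the proof.

\medskip\noindent\textit{The vertex.}
Choose it so that $-\sum_i\nu_i$ lies in the cone spanned by $\nu_1,\dots,\nu_n$. Adding the coordinates of this vector gives $\sum_jd_j\geq n\geq2$.

\medskip\noindent\textit{The prime.}
For any maximal cone, the coordinates $\eta_i$ with $\nu_i$ outside the cone form a basis of the dual lattice of $R$. Hence each $\eta_i$ is a primitive linear form on $R$. The lattice $R$ contains a vector with positive entries. Evaluating on it shows that $\sigma\neq0$, $\sigma\neq-\eta_i$ and $\sigma\neq\eta_k$. Also $\sigma\neq\eta_j$, because $\sum_jd_j\geq2$.

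If $\sigma$ is a multiple of some $\eta_i$, the factor is therefore an integer other than $0$ and $\pm1$. In this case let $p$ be a prime dividing it. Otherwise, let $p$ be so large that $\sigma$ and $\eta_i$ are linearly independent modulo $p$ for every $i$. In both cases, no $\eta_i$ vanishes identically on the kernel of $\sigma$ in $R\otimes\overline\F_p$. So this kernel contains a point $\bar\eta$ with no zero entry.

Extend the $p$-adic valuation to a valuation $v$ on $\Qb$. Its residue field is $\overline\F_p$. Every lift $\eta$ of $\bar\eta$ has $v(\eta_i)=0$ and $v(\sigma)>0$. In the coordinates $\eta_j$, the lifts form a product of infinite sets, so they are Zariski dense.

\medskip\noindent\textit{Semisimplicity.}
By the Batyrev--Givental presentation \cite{Bat93,Giv98}, $QH(X,\chi)$ is the coordinate ring of the scheme-theoretic fiber over $\chi$ of the map $\eta\mapsto\chi_\eta$. This map is defined on the complement of the coordinate hyperplanes in $R\otimes\Qb$. Under the identification $H_2(X;\Z)=R$, its logarithmic differential is the restriction to $R$ of the diagonal bilinear form with entries $1/\eta_i$. This form is definite at a positive vector. Hence the map is dominant, and its generic fiber is finite and reduced. So $QH(X,\chi_\eta)$ is semisimple for $\eta$ in a non-empty Zariski open set. We choose a lift in this set with $\sigma\neq0$.
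\end{proof}

\subsection{Projective spaces}

\begin{proof}[Proof of Theorem \ref{thm A}]
For $\C P^n$ we have $m=n+1$, $d_{n+1}=n$ and $\tau=1+\frac1n$. Take $\eta=(1,\dots,1)$. Then $\sigma=n$, the character $\chi_\eta$ is trivial, and the quantum cohomology is semisimple. Given $a\in[1,\tau)$, choose a prime $p$ dividing $n$, and let $v$ be a multiple of an extension of the $p$-adic valuation such that
$$v(n)=a-1 .$$
By Lemmas \ref{chart} and \ref{character} and Theorem \ref{thm D}, $\Theta_a$ is superheavy for the quasimorphism over $\Lambda_v$ of some field idempotent $e$.

The superpotential of the Clifford torus has the critical points $(\zeta,\dots,\zeta)$, where $\zeta^{n+1}=1$. The critical values $(n+1)\zeta$ are the distinct eigenvalues of multiplication by $c_1$. Since $\CO(c_1)$ is the critical value times the unit \cite{Aur07}, we have $\CO(e)\neq0$ at one of these points. Roots of unity have valuation zero. Thus Theorem \ref{thm D}, with $b=0$, shows that the Clifford torus is superheavy for the same quasimorphism.

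Displaceability for $a<1$ is known; see \cite{TV18} and, for the displacement energy, \cite{KY25}. We recall the argument. A compactly supported Hamiltonian isotopy of $\C\setminus(-\infty,0]$ moves $\gamma_a$ into the region $\{t<1\}$, which has area one. It lifts to a Hamiltonian isotopy which moves $\Theta_a$ into $\{\ell_1<1<\ell_{n+1}\}$. Exchanging two homogeneous coordinates displaces this set.
\end{proof}

\subsection{Vianna's tori}

Give a line in $\C P^2$ area $3$. Let $T_{\mathfrak m}$ be the monotone torus of a Markov triple $\mathfrak m$, and let $W_{\mathfrak m}$ be its superpotential. We use the following facts from \cite{Via16,PT20}; see \cite{ACGK} for the effect of mutation on Newton polygons. A change of spin structure only changes the signs of the variables, so it does not affect valuations.

\begin{enumerate}
\item The Newton polygon of $W_{\mathfrak m}$ is a triangle with primitive vertices, and the coefficients at the vertices are $\pm1$. The base of the almost toric fibration is the dual triangle. The segment from the center to the $i$-th node points along the primitive inward normal $N_i\in H^1(T_{\mathfrak m};\Z)$ of the $i$-th edge of the Newton triangle.
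\item We have $W_{(1,1,1)}=z_1+z_2+1/(z_1z_2)$. Let $\mathfrak m'$ be obtained from $\mathfrak m$ by mutating the first entry. Let $\delta$ be a primitive vector along the first edge, with $k=\langle N_2,\delta\rangle>0$ and $l=-\langle N_3,\delta\rangle>0$. Under a suitable identification of lattices,
$$W_{\mathfrak m'}\big(z\cdot(1+z^\delta)^{-N_1}\big)=W_{\mathfrak m}(z),\qquad(N_1',N_2',N_3')=(-N_1,\,N_2,\,N_3+lN_1).$$
The same holds for the other two entries.
\end{enumerate}
Here $t^N$ denotes the point $\gamma\mapsto t^{\langle N,\gamma\rangle}$ of $H^1(T_{\mathfrak m};\Qb^*)$.

\begin{lemma}\label{markov}
The function $W_{\mathfrak m}$ has a critical point of the form $A_1^{N_1}A_2^{N_2}A_3^{N_3}$, where the $A_i$ are pairwise coprime positive integers and $A_i>1$ whenever $m_i>1$.
\end{lemma}

\begin{proof}
Let $z$ be a rational critical point and $p$ a prime. We first show that $v_p(z)$ is a non-negative multiple of one of the $N_i$. Otherwise, the function $\langle v_p(z),-\rangle$ attains its minimum on the Newton triangle at a single vertex $\nu$. Dividing \eqref{critical} by $z^\nu$ and reducing modulo $p$ gives $\nu\equiv0$, which contradicts the primitivity of $\nu$.

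Every Markov triple is reached from $(1,1,1)$ by a sequence of mutations in which no entry is mutated twice in a row. We argue by induction along this sequence. We prove in addition that the entry mutated last carries the largest $A_i$. At the start, take $A_1=A_2=A_3=1$.

The initial normals $(-1,-1)$, $(-1,2)$, $(2,-1)$ span a sublattice of index three, and mutation preserves this sublattice. Hence at every step $k=|\det(N_1,N_2)|$ and $l=|\det(N_1,N_3)|$ are at least $3$.

Suppose that the first entry is mutated next. Then $A_1\leq M:=\max\{A_2,A_3\}$. At the given critical point we have $z^\delta=A_2^k/A_3^l$. The change of variables in fact 2 is a local isomorphism at positive points. It sends our critical point to
$$(A_1')^{N_1'}A_2^{N_2'}A_3^{N_3'},\qquad\text{where } A_1'=\frac{A_2^k+A_3^l}{A_1}.$$
If $p$ divides $A_2A_3$, then $v_p(A_1')=0$ by coprimality. For any other prime, the new point has valuation $v_p(A_1')N_1'$, so $v_p(A_1')\geq0$ by the first paragraph. Thus $A_1'$ is an integer coprime to $A_2A_3$. Finally, $A_1'\geq(M^3+1)/M>M\geq1$. This completes the induction, since an entry $m_i>1$ has been mutated at least once.
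\end{proof}

\begin{proof}[Proof of Theorem \ref{thm C}]
Let $z$ be the critical point of Lemma \ref{markov}, and let $p$ be a prime dividing $A_i$. Then $v_p(z)$ is a positive multiple of $N_i$. Hence every point $b$ of the segment equals $v(z)$ for a multiple $v$ of an extension of $v_p$. If $b$ lies before the node, action-angle coordinates give a chart containing $[0,b]$. The quantum cohomology of $\C P^2$ is semisimple, so Theorem \ref{thm D} applies.
\end{proof}

\begin{example}
The Markov triples $(1,1,2)$, $(1,2,5)$ and $(1,5,13)$ have $A$-values $(1,1,2)$, $(1,2,9)$ and $(1,9,365)$. Thus the segment belonging to the Markov number $5$ is detected by the prime $3$.
\end{example}

\section{Discussions}

\subsection{About the assumptions}

In cases (b) and (c) of Theorem \ref{thm B}, the tori $K_s$ can be taken in any neighborhood of the given monotone torus. For this local statement, an arithmetic assumption is necessary. The Clifford torus is a lift from the primitive divisor $\C P^{n-1}\subset\C P^n$, its critical points have roots of unity as coordinates, and all nearby toric fibers are displaceable.

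We use monotonicity of $X$ to have integer counts of curves. Rational virtual counts would not suffice, since their denominators can have negative valuation.

\subsection{The ends of the segments}

When the valuation of $p$ is large, the point $b$ leaves the base of the chart and Theorem \ref{thm D} gives no information. We expect that the superheavy set then becomes the skeleton at the end of the segment, and that the quasimorphism approaches one defined in characteristic $p$. For the conic in $\C P^2$, this agrees with the superheaviness of $\R P^2$ over $\F_2$. For the other Markov numbers it suggests the following question, which we leave open.

\begin{question}
Is the Lagrangian pinwheel at the $i$-th vertex of Vianna's triangle superheavy over $\F_p$ exactly when $p$ divides $A_i$?
\end{question}

\end{document}
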